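\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title[Wave interactions have codimension two]{Wave interactions have codimension two\\ for scalar conservation laws}
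\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a genuinely nonlinear scalar conservation law in any space dimension, the points that are neither continuity points nor shock points of an entropy solution form a set of Hausdorff codimension at least two for $\BV$ data, and of codimension strictly larger than one for bounded data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The structure theorem in one space dimension}
Let $u$ be the entropy solution, in the sense of Kru\v{z}kov \cite{Kru}, of
\begin{equation}\label{eq:CL}
\partial_tu+\dive_yf(u)=0\quad\text{in }\Omega:=(0,\infty)\times\RR^d,\qquad u(0,\cdot)=u_0\in L^\infty(\RR^d).
\end{equation}
Even when $u_0$ is smooth, $u$ develops shocks, which may later collide with each other and with other waves. If $d=1$ and $u_0$ has bounded variation, the outcome is described by the following classical fact.
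\begin{center}
\textbf{Structure theorem}: Outside a countable subset of $\Omega$, either $u$ is continuous or its rescalings converge to a single straight shock.
\end{center}

For convex fluxes this goes back to Oleinik \cite{Ole}, see also Dafermos \cite{Daf}. DiPerna \cite{DiP}, Liu \cite{Liu}, and Bressan--LeFloch \cite{BL} proved versions of it for systems, and Bianchini--Yu \cite{BY} treated general scalar fluxes. For merely bounded solutions we refer to De Lellis--Rivi\`ere \cite{DR} and Bianchini--Marconi \cite{BM}.
\smallskip

The theorem says much more than $u\in\BV$. A function of bounded variation in the plane is well behaved outside a set of zero length, whereas here the exceptional points have codimension two. The known explanations of this gain are one-dimensional. They rely on the ordering of characteristics, or on the interaction measure of Glimm--Lax \cite{GL}, whose mass is controlled by a potential counting the pairs of approaching waves. See \cite{BiMo,BaMo} for recent forms of such potentials.

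\subsection{Main result}
Our aim is to recover the codimension two in every space dimension. Set $n:=d+1$, write $x=(t,y)\in\RR^n$, and let
\[
A(v):=(v,f(v)),\qquad a:=A'.
\]
We fix a nondegenerate compact interval $I$, in which all solutions take their values. Throughout the paper $f$ is smooth and \emph{genuinely nonlinear}, meaning that for some integer $\ell$
\begin{equation}\label{eq:GN}
a(v),a'(v),\dots,a^{(\ell)}(v)\quad\text{span $\RR^n$, for every }v\in I.
\end{equation}
This covers every real analytic flux whose graph is not contained in a hyperplane. The model case, with $\ell=d$, is the \emph{Burgers flux}, for which $a(v)=(1,v,\dots,v^d)$.

The semicontinuous envelopes and the rescalings of $u$ are
\[
\underline u(x):=\lim_{r\searrow0}\essinf_{B_r(x)}u,\qquad \overline u(x):=\lim_{r\searrow0}\esssup_{B_r(x)}u,\qquad u_{x,r}(z):=u(x+rz).
\]
We call $x$ a \emph{continuity point} if $\underline u(x)=\overline u(x)$. A \emph{blow-up} of $u$ at $x$ is a limit in $L^1_\loc(\RR^n)$ of $u_{x,r_j}$, for some $r_j\searrow0$.
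\smallskip

The study of the fine structure for $d\ge2$ was begun by Vol'pert \cite{Vol} for $\BV$ solutions. De Lellis--Otto--Westdickenberg \cite{DOW} showed that every bounded entropy solution has a rectifiable jump set with strong traces, and Silvestre \cite{Sil} proved continuity away from that set. Related results for solutions with finite entropy production can be found in \cite{Mar,AMT}. For entropy solutions the picture is as follows.

\begin{thm}[\cite{Vol,DOW,Sil}]\label{thm:known}
For $\HH^d$-almost every $x\in\Omega$, either $x$ is a continuity point, or $u_{x,r}$ converges as $r\searrow0$ to a planar shock between two constant states.
\end{thm}

Theorem \ref{thm:known} allows the exceptional set to have the same dimension as the shocks themselves. If one insists on planar shocks, this cannot be improved. Indeed, Serre \cite{Ser} observed that for $d\ge2$ the front of a shock between two constant states may be merely Lipschitz, and such a front can fail to have a tangent plane on a set of dimension $d$, see Example \ref{ex:rough}. No interaction takes place at those points, so they should be counted as shock points. To make this precise, for $\alpha<\beta$ in $I$ we denote by $\CC(\alpha,\beta)$ the closed convex cone generated by the vectors
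\[
A(v)-A(\alpha)\quad\text{for }v\in[\alpha,\beta],\qquad\text{and}\qquad A(\alpha)-A(\beta).
\]

\begin{defn}\label{def:shock}
A \emph{composite shock} with \emph{states} $k_0<\dots<k_m$ in $I$, where $m\ge1$, is a function
\[
U=k_0+\sum_{i=1}^m(k_i-k_{i-1})\chi_{E_i},
\]
where $\RR^n\supsetneq E_1\supsetneq\dots\supsetneq E_m\neq\emptyset$ are open sets satisfying
\begin{equation}\label{eq:cone}
E_i+\CC(k_{i-1},k_i)\subseteq E_i\qquad\text{for }i=1,\dots,m.
\end{equation}
The sets $\partial E_i$ are the \emph{fronts} of $U$. If $m=1$, we call $U$ a \emph{simple shock}.
\end{defn}

The fronts are Lipschitz graphs, and \eqref{eq:cone} encodes the Rankine--Hugoniot and Oleinik conditions. Simple shocks are the solutions described in \cite{Ser}. A composite shock consists of finitely many of them, which may touch but never cross.

\begin{defn}\label{def:points}
We call $x$ a \emph{shock point} of $u$ if every blow-up of $u$ at $x$ is a composite shock with $k_0=\underline u(x)$ and $k_m=\overline u(x)$, all of whose fronts contain the origin. The \emph{interaction set} $S_u$ consists of the points that are neither continuity points nor shock points.
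\end{defn}

For $d=1$ the sets $E_i$ are half-planes, so the blow-up at a shock point is a single straight shock and $S_u$ is the classical exceptional set. The following is our main result.

\begin{thm}[Structure theorem in several space dimensions]\label{thm:main}
Let $d\ge1$, assume \eqref{eq:GN}, and let $u$ be the entropy solution of \eqref{eq:CL}.
\begin{enumerate}[label=\rm\roman*)]
\item If $u_0\in\BV_\loc(\RR^d)$, then $\dim_\HH S_u\le d-1$.
\item If $u_0$ is only bounded, then $\dim_\HH S_u\le d-\frac1{2\ell+1}$.
\item In both cases the shock points are contained in countably many Lipschitz hypersurfaces.
\end{enumerate}
\end{thm}

The bound in i) is attained, see Example \ref{ex:merge}. We know of no earlier bound below $d$ when $d\ge2$, even for smooth initial data. An interaction set of codimension two is sometimes taken as a hypothesis, for instance in the error analysis of \cite{CLL}.

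For the Burgers flux with $d\ge3$, blow-ups with three states can occur on a set of dimension $d$, so composite shocks cannot be dispensed with, see Example \ref{ex:three}. For $d=2$ they can, and the result takes a more familiar form.

\begin{cor}\label{cor:2D}
Let $u$ be the entropy solution of $\partial_tu+\partial_{y_1}(u^2/2)+\partial_{y_2}(u^3/3)=0$ with $u_0\in L^\infty\cap\BV_\loc(\RR^2)$. Then every $x\in(0,\infty)\times\RR^2$ outside a set of Hausdorff dimension at most $1$ is either a continuity point, or lies on the front $\Gamma$ of a simple shock $U$ such that, for every $\theta\in(0,1)$,
\begin{equation}\label{eq:nontangential}
\lim_{r\searrow0}\ \esssup\big\{|u(z)-U(z)|\,:\,z\in B_r(x),\ \dist(z,\Gamma)\ge\theta|z-x|\big\}=0.
\end{equation}
For $u_0\in L^\infty(\RR^2)$ the same holds outside a set of dimension at most $9/5$.
\end{cor}

We prove a local and quantitative statement, Theorem \ref{thm:local}. For $\BV$ data it shows that the points where $u$ is far from all constants and all composite shocks at scale $r$ occupy a volume $O(r^2)$. It also shows that the points at which \emph{no} blow-up is a constant or a composite shock have $\sigma$-finite $\HH^{d-1}$-measure.

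We do not prove that the whole of $S_u$ has $\sigma$-finite $\HH^{d-1}$-measure, so for $d=1$ our result is slightly weaker than the classical one. Nor do we claim that the exponent in ii) is optimal. It comes from the regularizing effect of \cite{LPT}, and any better Sobolev exponent, such as those in \cite{TT}, improves it accordingly. Finally, we do not address the conjecture of \cite{DOW} that the entropy dissipation is concentrated on the jump set.

\subsection{Outline of the proof}
We need a replacement for the Glimm--Lax measure. Let $\mu^u_k$ be the dissipation measure of the entropy $|u-k|$. A shock between $\alpha$ and $\beta$ contributes to $\mu_k^u$ only if $\alpha<k<\beta$, that is, at levels that the shock jumps over. When two shocks merge, the state that separated them is jumped over by the outgoing shock. This suggests measuring the dissipation at the levels that $u$ attains nearby, and we set
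\begin{equation}\label{eq:defI}
\II(u;x,r):=\frac1{r^{2n-1}}\int_{B_r(x)}\mu^u_{u(z)}\big(B_r(x)\big)\de z.
\end{equation}
This quantity is invariant under rescaling.
\smallskip

The first ingredient is Proposition \ref{prop:interaction}. For a $\BV$ solution, the sum of $\II$ over disjoint balls of radius $r$ is $O(r^{1-d})$, which is better by a full power of $r$ than the bound given by the finiteness of the dissipation. The proof is the doubling of variables of Kru\v{z}kov \cite{Kru}, carried out at a fixed scale as in Kuznetsov \cite{Kuz}. We compare $u$ with itself and keep the nonnegative term that is usually discarded.
\smallskip

The second ingredient is a Liouville theorem, Theorem \ref{thm:liouville}: the entire solutions on which $\II$ vanishes are exactly the constants and the composite shocks. The reason is that the superlevel sets of such a solution are cylinders, and nested cylinders whose axes span $\RR^n$ must be trivial. Since blow-ups at exceptional points are not known to be $\BV$, the argument has to work for bounded solutions. The description of two-valued solutions by cones is due to Serre \cite{Ser}, who also exploits equality in the $L^1$-contraction, between a solution and given shocks, to identify long-time limits.
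\smallskip

These two facts are combined by a blow-up argument, in the spirit of \cite{DOW}. The oscillation estimate of Silvestre \cite{Sil} then turns the information on blow-ups into pointwise information.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects the results on entropy solutions that we quote, and the elementary geometry of composite shocks.

Section \ref{sec:main} contains the proofs. The interaction estimate is in Section \ref{sec:estimate}. The Liouville theorem and its pointwise consequences are in Section \ref{sec:aux}. Theorem \ref{thm:main} and Corollary \ref{cor:2D} are deduced in Section \ref{sec:final}.

Appendix \ref{sec:examples} gives the three examples mentioned above.

\section{Preliminaries}\label{sec:prelim}
Balls are open balls of $\RR^n$, and $B_r:=B_r(0)$. We write $|E|$ for the Lebesgue measure of $E$, and $v\vee k:=\max\{v,k\}$. The value of a constant $C$ may differ from one occurrence to the next.

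We shall use the following consequence of \eqref{eq:GN}:
\begin{equation}\label{eq:zeros}
\text{for every $\nu\in\RR^n\setminus\{0\}$, the function $\nu\cdot a$ has finitely many zeros in $I$.}
\end{equation}
Indeed, all the derivatives of $\nu\cdot a$ would vanish at an accumulation point of zeros.

\subsection{Entropy solutions}
The Kru\v{z}kov flux
\[
q(v,k):=\sgn(v-k)\big(A(v)-A(k)\big)
\]
is Lipschitz on $I\times I$ and satisfies
\begin{equation}\label{eq:q}
q(v,k)=q(k,v),\qquad |q(v,k)|\le C|v-k|.
\end{equation}

\begin{defn}
Let $G\subseteq\RR^n$ be open. A measurable function $u\colon G\to I$ is an \emph{entropy solution} in $G$ if the distribution $\mu_k^u:=-\dive q(u,k)$ is nonnegative for every $k\in I$.
\end{defn}

Thus $\mu^u_k$ is a Radon measure, and
\begin{equation}\label{eq:mu}
\int\varphi\de\mu^u_k=\int q(u(w),k)\cdot\nabla\varphi(w)\de w\qquad\text{for }\varphi\in C^\infty_c(G).
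\end{equation}
The right-hand side is continuous in $k$. Hence $k\mapsto\mu^u_k(B)$ is lower semicontinuous for every ball $B$, and \eqref{eq:defI} is well defined when $B_r(x)\subseteq G$. A change of variables gives
\begin{equation}\label{eq:scaling}
\II(u_{x,r};0,R)=\II(u;x,Rr).
\end{equation}
Choosing for $k$ the two endpoints of $I$, we get $\dive A(u)=0$. Since $2A(v\vee k)=A(v)+A(k)+q(v,k)$, it follows that
\begin{equation}\label{eq:max}
\dive A(u\vee k)=-\tfrac12\mu^u_k.
\end{equation}

We quote two theorems. The first one gathers the known regularity and compactness properties. Note that \eqref{eq:GN} implies the nondegeneracy condition of \cite{LPT}, namely $|\{v\in I:|\nu\cdot a(v)|<\delta\}|\le C\delta^{1/\ell}$ for $|\nu|=1$, see \cite[Section 2.3]{Sil}.

\begin{thm}\label{thm:LPT}
The following hold.
\begin{enumerate}[label=\rm\roman*)]
\item {\rm(\cite{Vol,Kru})} If $u_0\in\BV_\loc(\RR^d)$, the entropy solution of \eqref{eq:CL} belongs to $\BV_\loc(\Omega)$.
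\item {\rm(\cite{LPT})} For every bounded $u_0$, it belongs to $W^{s,1}_\loc(\Omega)$ for all $0<s<\frac1{2\ell+1}$.
\item {\rm(\cite{LPT}, see also \cite[Section 5]{Sil})} Every sequence of entropy solutions in an open set $G$ has a subsequence converging in $L^1_\loc(G)$ to an entropy solution.
\end{enumerate}
\end{thm}

In \cite{LPT} the data are also integrable. This is immaterial for ii), by finite speed of propagation. By iii) and a diagonal argument, every sequence $r_j\searrow0$ has a subsequence along which $u_{x,r_j}$ converges, and blow-ups are entropy solutions in $\RR^n$.

The second theorem is the De Giorgi type estimate of \cite{Sil}, applied to the nonnegative subsolutions $(u-k)_+$ and $(u-k)_-$.

\begin{thm}[\cite{Sil}]\label{thm:silvestre}
There are $C,\gamma>0$, depending only on $f$ and $I$, such that for every entropy solution $u$ in $B_{2r}(x)$ and every $k\in I$,
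\[
\esssup_{B_r(x)}\,(u-k)_\pm\le C\Big(\frac1{r^n}\int_{B_{2r}(x)}(u-k)_\pm\de z\Big)^\gamma.
\]
\end{thm}

\begin{lem}\label{lem:semicont}
Let $u_j\to U$ in $L^1_\loc(G)$ be entropy solutions, and let $z_j\to z\in G$. Then
\[
\limsup_{j\to\infty}\overline{u_j}(z_j)\le\overline U(z),\qquad\liminf_{j\to\infty}\underline{u_j}(z_j)\ge\underline U(z).
\]
\end{lem}
\begin{proof}
For small $\rho>0$ let $k:=\esssup_{B_{2\rho}(z)}U$. Then $(u_j-k)_+\to0$ in $L^1(B_{2\rho}(z))$, so Theorem \ref{thm:silvestre} gives $\limsup_j\overline{u_j}(z_j)\le k$. Now let $\rho\searrow0$. The second inequality is symmetric.
\end{proof}

\subsection{Composite shocks}
By \eqref{eq:zeros}, the vectors $A(v)-A(\alpha)$ with $\alpha<v<\beta$ span $\RR^n$. Therefore each cone $\CC(\alpha,\beta)$ has nonempty interior. The next lemma is standard, compare \cite[Section 2]{Ser}.

\begin{lem}\label{lem:monotone}
Let $\CC\subseteq\RR^n$ be a closed convex cone, and let $e\in\inte\CC$ be a unit vector.
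\begin{enumerate}[label=\rm\roman*)]
\item If $F$ is measurable and $h\cdot D\chi_F\ge0$ in the sense of distributions for all $h\in\CC$, then $F$ agrees up to a null set with an open set $E$ such that $E+\CC\subseteq E$.
\item If $E$ is open, $E+\CC\subseteq E$, and $E\ne\emptyset,\RR^n$, then $E$ is the strict epigraph, in the direction $e$, of a Lipschitz function on $e^\perp$.
\end{enumerate}
\end{lem}
\begin{proof}
For i), let $E$ be the set of points of density one of $F$. For each $h\in\CC$ we have $F+h\subseteq F$ up to a null set, hence $E+\CC\subseteq E$. If $z\in E$, the cone $z-\inte\CC$ has positive density at $z$, so it contains some $z'\in E$. Then $z\in z'+\inte\CC\subseteq E$, which shows that $E$ is open.

For ii), pick $z_+\in E$ and $z_-\notin E$. Every line parallel to $e$ meets $z_++\CC$, which is contained in $E$, and $z_--\CC$, which is disjoint from $E$. So $\psi(z):=\inf\{\tau:z+\tau e\in E\}$ is finite on $e^\perp$, and $E$ is its strict epigraph. The function $\psi$ is Lipschitz because $\CC$ contains a circular cone around $e$.
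\end{proof}

We denote by $\FF$ the family consisting of the constants in $I$ and of all composite shocks. It is invariant under translations and dilations of $\RR^n$. If $U$ is a composite shock and $E_0:=\RR^n$, then Lemma \ref{lem:monotone} ii) gives
\begin{equation}\label{eq:envelopes}
\overline U(z)=\max\{k_i:z\in\overline{E_i}\},\qquad\underline U(z)=\max\{k_i:z\in E_i\}.
\end{equation}

\begin{lem}\label{lem:composite}
Let $U$ be a composite shock with states $k_0<\dots<k_m$.
\begin{enumerate}[label=\rm\roman*)]
\item $U$ is an entropy solution in $\RR^n$, and $\mu^U_{k_i}=0$ for $i=0,\dots,m$.
\item If $k:=\underline U(w)<k':=\overline U(z)$, then $w-z\notin\inte\CC(k,k')$.
\item There is $\nu\neq0$ such that $v\mapsto\nu\cdot(A(v)-A(k_0))$ is nonnegative on $[k_0,k_m]$ and vanishes at every $k_i$. In particular, $2m\le d+1$ for the Burgers flux.
\end{enumerate}
\end{lem}
\begin{proof}
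Write $\CC_i:=\CC(k_{i-1},k_i)$ and $b_i:=A(k_i)-A(k_{i-1})$, and note that $\pm b_i\in\CC_i$.

\textbf{Item i).} By \eqref{eq:cone}, $h\cdot D\chi_{E_i}\ge0$ for $h\in\CC_i$, and in particular $b_i\cdot D\chi_{E_i}=0$. As $A(U)=A(k_0)+\sum_ib_i\chi_{E_i}$, we get $\dive A(U)=0$. Hence \eqref{eq:max} holds for $U$, and $\mu_k^U=0$ if $k\le k_0$ or $k\ge k_m$. If $k\in[k_{j-1},k_j]$, then
\[
A(U\vee k)=A(k)-\big(A(k)-A(k_{j-1})\big)\chi_{E_j}+\sum_{i\ge j}b_i\chi_{E_i}.
\]
Thus $\mu^U_k=2(A(k)-A(k_{j-1}))\cdot D\chi_{E_j}$, which is nonnegative and vanishes for $k=k_{j-1},k_j$.

\textbf{Item ii).} By \eqref{eq:envelopes} there are $i<j$ with $k=k_i$, $k'=k_j$, $w\notin E_{i+1}$, and $z\in\overline{E_j}$. Let $\mathsf D:=\CC_{i+1}+\dots+\CC_j$. Using \eqref{eq:cone} and the inclusions $E_l\subseteq E_{l-1}$ alternately, we find
\begin{equation}\label{eq:chain}
E_j+\mathsf D\subseteq E_{i+1}.
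\end{equation}
The convex cone $\mathsf D$ contains all the generators of $\CC(k,k')$, because it contains $\pm b_{i+1},\dots,\pm b_j$ and $A(v)-A(k_{l-1})$ for $v\in[k_{l-1},k_l]$, $i<l\le j$. Therefore $\inte\CC(k,k')\subseteq\inte\overline{\mathsf D}=\inte\mathsf D$. If $w-z$ belonged to this set, then $w-z'\in\mathsf D$ for some $z'\in E_j$ close to $z$, and \eqref{eq:chain} would give $w\in E_{i+1}$.

\textbf{Item iii).} The inclusion \eqref{eq:chain} also holds for $i=0$ and $j=m$. Since $E_m\ne\emptyset$ and $E_1\neq\RR^n$, the convex cone $\CC_1+\dots+\CC_m$ is not $\RR^n$. So there is $\nu\ne0$ with $\nu\cdot h\ge0$ for $h\in\CC_i$ and all $i$. In particular $\nu\cdot b_i=0$, and $\nu$ has the required properties. For the Burgers flux we obtain a nonzero polynomial of degree at most $d+1$, with roots at $k_0,k_m$ and multiple roots at $k_1,\dots,k_{m-1}$. Hence $2+2(m-1)\le d+1$.
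\end{proof}

\section{Main results}\label{sec:main}

\subsection{The interaction estimate}\label{sec:estimate}
Let $s\in(0,1]$. We say that $u$ has \emph{regularity $s$} in $G$ if for every compact set $K\subseteq G$ there is $C$ such that
\begin{equation}\label{eq:reg}
\int_K|u(z+h)-u(z)|\de z\le C|h|^s\qquad\text{for all sufficiently small }h\in\RR^n.
\end{equation}
Functions in $\BV_\loc(G)$ have regularity $1$, and functions in $W^{s,1}_\loc(G)$ have regularity $s$.

\begin{prop}[Interaction estimate]\label{prop:interaction}
Let $u$ be an entropy solution with regularity $s$ in $G$, and let $K\subseteq G$ be compact. There are $C,r_0>0$ with the following property. If $r\le r_0$, and $x_1,\dots,x_M\in K$ are such that the balls $B_r(x_i)$ are pairwise disjoint, then
\begin{equation}\label{eq:interaction}
\sum_{i=1}^M\II(u;x_i,r)\le Cr^{s-d}.
\end{equation}
Consequently, for every $\delta>0$, the set
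\[
T(\delta,r):=\{x\in K:\II(u;x,r)\ge\delta\}
\]
can be covered by at most $C\delta^{-1}r^{s-d}$ balls of radius $2r$.
\end{prop}
\begin{proof}
Fix a nonnegative $\varphi\in C_c^\infty(G)$ equal to $1$ near $K$, and a compact neighbourhood $K'\subseteq G$ of its support. Fix also an even function $\zeta\in C_c^\infty(B_3)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_2$. Define
\[
\Phi(w,z):=\varphi\Big(\frac{w+z}2\Big)\,\zeta\Big(\frac{w-z}r\Big).
\]
If $r_0$ is small and $r\le r_0$, then $\Phi$ is supported in $K'\times K'$, and $\Phi=1$ on $B_r(x)\times B_r(x)$ for every $x\in K$. As the measures $\mu_k^u$ are nonnegative and the balls are disjoint,
\begin{equation}\label{eq:Lambda}
r^{2n-1}\sum_{i=1}^M\II(u;x_i,r)\le\Lambda:=\int\Big(\int\Phi(w,z)\de\mu^u_{u(z)}(w)\Big)\de z.
\end{equation}
For each $z$ we apply \eqref{eq:mu} with $k=u(z)$ and test function $\Phi(\cdot,z)$. This gives
\begin{align*}
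\Lambda={}&\frac12\iint q(u(w),u(z))\cdot\nabla\varphi\Big(\frac{w+z}2\Big)\,\zeta\Big(\frac{w-z}r\Big)\de w\de z\\
&+\frac1r\iint q(u(w),u(z))\cdot\nabla\zeta\Big(\frac{w-z}r\Big)\,\varphi\Big(\frac{w+z}2\Big)\de w\de z.
\end{align*}
Since $q$ is symmetric and $\nabla\zeta$ is odd, the second integrand changes sign when $w$ and $z$ are exchanged. So the second integral is zero. By \eqref{eq:q} and \eqref{eq:reg}, after possibly decreasing $r_0$,
\[
\Lambda\le C\int_{B_{3r}}\int_{K'}|u(z+h)-u(z)|\de z\de h\le Cr^{n+s}.
\]
Together with \eqref{eq:Lambda} this proves \eqref{eq:interaction}, because $n+s-(2n-1)=s-d$.

By \eqref{eq:interaction}, a subset of $T(\delta,r)$ whose points have mutual distances at least $2r$ has at most $C\delta^{-1}r^{s-d}$ elements. The balls of radius $2r$ centred at the points of a maximal such subset cover $T(\delta,r)$.
\end{proof}

\subsection{Auxiliary results}\label{sec:aux}
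We begin with the converse of Lemma \ref{lem:composite} i).

\begin{thm}[Liouville theorem]\label{thm:liouville}
Let $U$ be an entropy solution in $\RR^n$ such that $\mu^U_{U(z)}=0$ for almost every $z\in\RR^n$. Then $U\in\FF$.
\end{thm}
\begin{proof}
Let $Z$ be the essential range of $U$, that is, the set of all $k$ such that $\{|U-k|<\eps\}$ has positive measure for every $\eps>0$. It is compact, and $U\in Z$ almost everywhere. By \eqref{eq:mu} the set $\{k\in I:\mu_k^U=0\}$ is closed, and by assumption it contains $U(z)$ for almost every $z$. Hence it contains $Z$, and \eqref{eq:max} yields
\begin{equation}\label{eq:divfree}
\dive A(U\vee k)=0\qquad\text{for every }k\in Z.
\end{equation}
We may assume that $U$ is not constant, so that $\min Z<\max Z$. Let $F_k:=\{U>k\}$. We call $h\in\RR^n$ an \emph{axis} if $h\cdot D\chi_{F_k}=0$ for some $k\in(\min Z,\max Z)$.
\medskip

\textbf{Step 1: The axes lie in a hyperplane.}
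Suppose instead that some axes $h_1,\dots,h_n$ form a basis of $\RR^n$. We order them so that the corresponding levels satisfy $k_1\le\dots\le k_n$. For every $\tau\in\RR$ we have $F_{k_i}+\tau h_i=F_{k_i}$ up to a null set, and moreover $F_{k_n}\subseteq\dots\subseteq F_{k_1}$. Therefore, for all $\tau_1,\dots,\tau_n\in\RR$,
\[
F_{k_n}+\tau_nh_n+\dots+\tau_1h_1\subseteq F_{k_1}\qquad\text{up to a null set}.
\]
So every translate of $F_{k_n}$ meets $\RR^n\setminus F_{k_1}$ in a null set. But both sets have positive measure, since $\min Z<k_1\le k_n<\max Z$. Translating a density point of the first onto a density point of the second, we reach a contradiction.

From now on we fix $\nu\neq0$ orthogonal to all the axes.
\medskip

\textbf{Step 2: $Z$ has empty interior.}
Suppose that $Z$ contains a nonempty open interval $J$. For $\varphi\in C_c^\infty(\RR^n)$, the function $k\mapsto\int A(U\vee k)\cdot\nabla\varphi\de z$ vanishes on $J$ by \eqref{eq:divfree}. All but countably many $k\in J$ satisfy $|\{U=k\}|=0$. At any such $k$ we can differentiate under the integral sign, by dominated convergence, and we obtain
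\[
\int(1-\chi_{F_k})\,a(k)\cdot\nabla\varphi\de z=0.
\]
Thus $a(k)$ is an axis, and $\nu\cdot a(k)=0$. This contradicts \eqref{eq:zeros}.
\medskip

\textbf{Step 3: The gaps of $Z$.}
Let $(\alpha,\beta)$ be a bounded component of $\RR\setminus Z$, and let $F:=\{U\ge\beta\}$. Then $U\le\alpha$ almost everywhere outside $F$. Hence, for $k\in[\alpha,\beta]$,
\[
A(U\vee k)-A(U\vee\beta)=\big(A(k)-A(\beta)\big)(1-\chi_F)\qquad\text{almost everywhere}.
\]
We take the divergence and use \eqref{eq:max}, recalling that $\mu^U_\alpha=\mu^U_\beta=0$. This gives
\[
\big(A(k)-A(\beta)\big)\cdot D\chi_F=\tfrac12\mu_k^U\ge0,\qquad\big(A(\alpha)-A(\beta)\big)\cdot D\chi_F=0.
\]
It follows that
\begin{equation}\label{eq:gap}
h\cdot D\chi_F\ge0\qquad\text{for every }h\in\CC(\alpha,\beta).
\end{equation}
Since $F=F_k$ up to a null set for $k\in(\alpha,\beta)$, the vector $A(\beta)-A(\alpha)$ is an axis. By Rolle's theorem, $\nu\cdot a$ has a zero in $(\alpha,\beta)$.
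\medskip

\textbf{Step 4: Conclusion.}
By Step 3 and \eqref{eq:zeros}, the set $\RR\setminus Z$ has finitely many components. By Step 2, $Z$ is then a finite set $\{k_0<\dots<k_m\}$. By \eqref{eq:gap} and Lemma \ref{lem:monotone} i), the set $E_i$ of points of density one of $\{U\ge k_i\}$ is open and satisfies \eqref{eq:cone}. These sets are nested. Each $k_i$ is attained on a set of positive measure, so that $\RR^n\supsetneq E_1\supsetneq\dots\supsetneq E_m\ne\emptyset$.
\end{proof}

\begin{lem}\label{lem:compact}
Let $R_j\to\infty$, and let $u_j$ be entropy solutions in $B_{R_j}$ such that $\II(u_j;0,R)\to0$ for every fixed $R>0$. Then a subsequence converges in $L^1_\loc(\RR^n)$ to an element of $\FF$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:LPT} iii), a subsequence converges to an entropy solution $U$ in $\RR^n$. For $R>0$ and $\varphi\in C_c^\infty(\RR^n)$, formula \eqref{eq:mu} and the Lipschitz continuity of $q$ give
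\begin{equation}\label{eq:continuity}
\begin{split}
\int_{B_R}\Big(\int\varphi\de\mu^{u_j}_{u_j(z)}\Big)\de z&=\int_{B_R}\int q(u_j(w),u_j(z))\cdot\nabla\varphi(w)\de w\de z\\
&\longrightarrow\int_{B_R}\Big(\int\varphi\de\mu^U_{U(z)}\Big)\de z.
\end{split}
\end{equation}
If $0\le\varphi\le1$ is supported in $B_R$, the left-hand side is at most $R^{2n-1}\II(u_j;0,R)$, so the limit is zero. Letting $\varphi$ increase to $\chi_{B_R}$, and then $R\to\infty$, we find $\mu^U_{U(z)}=0$ for almost every $z$. Theorem \ref{thm:liouville} applies.
\end{proof}

The next proposition shows that $\II$ detects the interaction set exactly.

\begin{prop}\label{prop:criterion}
Let $u$ be an entropy solution in $G$. Then
\[
S_u=\Big\{x\in G:\limsup_{r\searrow0}\II(u;x,r)>0\Big\}.
\]
\end{prop}
\begin{proof}
Assume that $\II(u;x,r)\to0$, and let $U$ be a blow-up at $x$. By \eqref{eq:scaling} and Lemma \ref{lem:compact}, $U\in\FF$. Clearly $\underline u(x)\le U\le\overline u(x)$ almost everywhere. On the other hand, Lemma \ref{lem:semicont} with $z_j=0$ gives $\overline u(x)\le\overline U(0)$ and $\underline u(x)\ge\underline U(0)$. Therefore
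\begin{equation}\label{eq:extreme}
\underline u(x)=\underline U(0)=\essinf U,\qquad\overline u(x)=\overline U(0)=\esssup U.
\end{equation}
If $x$ is not a continuity point, then $U$ is a composite shock with $k_0=\underline u(x)$ and $k_m=\overline u(x)$. By \eqref{eq:envelopes} and \eqref{eq:extreme} we have $0\in\overline{E_m}\setminus E_1$, and this set is contained in every front. So $x$ is a shock point.

Conversely, let $x\notin S_u$ and $r_j\searrow0$. Along a subsequence, $u_j:=u_{x,r_j}$ converges to some $U\in\FF$. We apply \eqref{eq:continuity} with $R=1$ and with $\varphi\ge0$ equal to $1$ on $B_1$. The left-hand side is at least $\II(u;x,r_j)$, and the limit is zero by Lemma \ref{lem:composite} i). Hence $\II(u;x,r)\to0$.
\end{proof}

We now examine the shock points more closely.

\begin{prop}\label{prop:lipschitz}
The shock points of an entropy solution $u$ are contained in countably many Lipschitz hypersurfaces.
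\end{prop}
\begin{proof}
Fix $\alpha<\beta$ in $I$. Choose $v_1,\dots,v_n\in(\alpha,\beta)$ such that the vectors $A(v_i)-A(\alpha)$ form a basis, and let $e$ be their sum. If $k$ is close to $\alpha$ and $h$ is close to $e$, then $h$ is a positive combination of the vectors $A(v_i)-A(k)$. So there is $\eta>0$, smaller than $|e|$ and $(\beta-\alpha)/2$, such that
\begin{equation}\label{eq:uniformcone}
B_\eta(e)\subseteq\CC(k,k')\qquad\text{for all }(k,k')\in W:=\{(k,k')\in I^2:|k-\alpha|\le\eta,\ |k'-\beta|\le\eta\}.
\end{equation}
Countably many such sets $W$ cover $\{(\alpha,\beta)\in I^2:\alpha<\beta\}$. It is therefore enough to treat the set $\Sigma$ of shock points $x$ with $(\underline u(x),\overline u(x))\in W$, for one of them.

Let $\mathsf K:=\{rh:r>0,\ |h-e|\le\eta/2\}$. We claim that for every $x\in\Sigma$ there is $\rho(x)>0$ such that
\[
\Sigma\cap B_{\rho(x)}(x)\cap(x+\mathsf K)=\emptyset.
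\]
If not, there are $r_j\searrow0$ and $h_j\to h\in B_\eta(e)$ with $x+r_jh_j\in\Sigma$. We may assume that $u_{x,r_j}$ converges to a composite shock $U$. Set $k:=\underline U(h)$ and $k':=\overline U(0)=\overline u(x)$. By Lemma \ref{lem:semicont},
\[
\alpha-\eta\le\underline u(x)\le k\le\liminf_{j\to\infty}\underline u(x+r_jh_j)\le\alpha+\eta.
\]
So $(k,k')\in W$, and $h\in\inte\CC(k,k')$ by \eqref{eq:uniformcone}. This contradicts Lemma \ref{lem:composite} ii), and proves the claim.

For each integer $j\ge1$, we split $\{x\in\Sigma:\rho(x)\ge1/j\}$ into countably many pieces of diameter less than $1/j$. The difference of two points of the same piece never belongs to $\mathsf K\cup(-\mathsf K)$. Hence each piece is the graph of a Lipschitz function defined on a subset of $e^\perp$, and this function has a Lipschitz extension to $e^\perp$.
\end{proof}

The blow-ups at a shock point need not be unique. When they are all simple, however, one fixed shock approximates $u$ at all small scales.

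\begin{prop}\label{prop:single}
Let $x$ be a shock point of $u$ at which every blow-up is a simple shock. Then there is a simple shock $U$, whose front $\Gamma$ contains $x$, such that
\begin{equation}\label{eq:L1approx}
\lim_{r\searrow0}\frac1{r^n}\int_{B_r(x)}|u-U|\de z=0.
\end{equation}
Moreover, \eqref{eq:nontangential} holds for every $\theta\in(0,1)$.
\end{prop}
\begin{proof}
After a translation, $x=0$. Set $\alpha:=\underline u(0)$, $\beta:=\overline u(0)$, $c:=(\alpha+\beta)/2$, and $\CC:=\CC(\alpha,\beta)$. Fix a unit vector $e\in\inte\CC$. Since a simple shock with states $\alpha,\beta$ exists, $\CC\ne\RR^n$, that is, $0\notin\inte\CC$. The sets
\[
P:=\{\overline u\ge c\},\qquad Q:=\{\underline u\le c\}
\]
both contain the origin. For small $r>0$ let
\[
\eps(r):=\sup\big\{\eps\ge0:w-z-\eps re\in\CC\text{ for some }z\in P\cap\overline{B_r},\ w\in Q\cap\overline{B_r}\big\}.
\]

We first show that $\eps(r)\to0$ as $r\searrow0$. Otherwise there are $\eps>0$, $r_j\searrow0$, and $z_j,w_j\in\overline{B_1}$ with $r_jz_j\in P$, $r_jw_j\in Q$, and $w_j-z_j\in\eps e+\CC$. Along a subsequence $z_j\to z$, $w_j\to w$, and $u_{0,r_j}$ converges to a simple shock $V$ with states $\alpha,\beta$. Lemma \ref{lem:semicont} gives $\overline V(z)\ge c\ge\underline V(w)$, so $\overline V(z)=\beta$ and $\underline V(w)=\alpha$. But $w-z\in\eps e+\CC\subseteq\inte\CC$, against Lemma \ref{lem:composite} ii).

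Hence, for some $r_0>0$, the function $\sigma(r):=r\sup_{0<\rho\le r}\eps(\rho)$ is finite on $(0,r_0]$, and $\sigma(r)=o(r)$. Set $\sigma(0):=0$. For all $z\in P\cap B_{r_0}$ and $w\in Q\cap B_{r_0}$ we have
\begin{equation}\label{eq:separate}
w-\sigma(|w|)e\notin z+\sigma(|z|)e+\inte\CC.
\end{equation}
This is clear if $z=w=0$. In the other cases let $r:=\max\{|z|,|w|\}$. If \eqref{eq:separate} failed, then $w-z-\eps(r)re$ would lie in $\inte\CC$, contrary to the definition of $\eps(r)$.

Now define
\[
E:=\bigcup_{z\in P\cap B_{r_0}}\big(z+\sigma(|z|)e+\inte\CC\big),\qquad U:=\alpha+(\beta-\alpha)\chi_E,\qquad\Gamma:=\partial E.
\]
The set $E$ is open and $E+\CC\subseteq E$. It contains $\inte\CC$, and it does not contain the origin, by \eqref{eq:separate} with $w=0$. So $U$ is a simple shock and $0\in\Gamma$.

Let $r\le r_0$. If $z\in P\cap B_r$, then $z+\sigma(|z|)e\in\overline E$. If $w\in Q\cap B_r$, then $w-\sigma(|w|)e\notin E$ by \eqref{eq:separate}. Consequently, within $B_r$, the set $N:=(P\setminus E)\cup(Q\cap E)$ lies at distance at most $\sigma(r)$ from the Lipschitz graph $\Gamma$. Thus $|N\cap B_r|=o(r^n)$. Almost everywhere outside $N$ we have $u>c$ in $E$ and $u<c$ off $E$, so that $|u-U|=\dist(u,\{\alpha,\beta\})$ there. The average of the last function over $B_r$ tends to zero, because all blow-ups take values in $\{\alpha,\beta\}$. This proves \eqref{eq:L1approx}.

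Finally, let $z\neq0$ satisfy $\dist(z,\Gamma)\ge\theta|z|$. Then $U$ equals a constant $k$ on $B_{\theta|z|}(z)\subseteq B_{2|z|}$. By \eqref{eq:L1approx}, the average of $|u-k|$ over this ball tends to zero as $|z|\to0$, uniformly in such $z$. Theorem \ref{thm:silvestre} then gives \eqref{eq:nontangential}.
\end{proof}

\subsection{The structure theorem}\label{sec:final}
We measure the distance of $u$ from the family $\FF$ at scale $r$ by
\[
\mathcal D(u;x,r):=\inf_{U\in\FF}\frac1{r^n}\int_{B_r(x)}|u-U|\de z.
\]
We also let $S^*_u\subseteq S_u$ be the set of points at which no blow-up belongs to $\FF$.

\begin{thm}\label{thm:local}
Let $u$ be an entropy solution with regularity $s\in(0,1]$ in an open set $G\subseteq\RR^n$.
\begin{enumerate}[label=\rm\roman*)]
\item $\dim_\HH S_u\le d-s$.
\item $S_u^*$ has $\sigma$-finite $\HH^{d-s}$-measure.
\item For every compact $K\subseteq G$ and every $\eps>0$ there is $C$ such that, for all small $r>0$,
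\[
\big|\{x\in K:\mathcal D(u;x,r)\ge\eps\}\big|\le Cr^{1+s}.
\]
\end{enumerate}
\end{thm}
\begin{proof}
Fix a compact set $K\subseteq G$, and let $T(\delta,r)$ be as in Proposition \ref{prop:interaction}. Directly from \eqref{eq:defI},
\begin{equation}\label{eq:monotone}
\II(u;x,r)\le(r'/r)^{2n-1}\,\II(u;x,r')\qquad\text{for }r\le r'.
\end{equation}

\textbf{Item i).} By Proposition \ref{prop:criterion} and \eqref{eq:monotone}, for every $x\in S_u\cap K$ there is a rational $\delta>0$ such that $x\in T(\delta,2^{-j})$ for infinitely many $j$. Fix $\delta$, and let $T_\delta$ be the set of points with this property. For every large $J$ we can cover $T_\delta$ by the balls that Proposition \ref{prop:interaction} provides for the sets $T(\delta,2^{-j})$ with $j\ge J$. Hence, for $\lambda>d-s$,
\[
\HH^\lambda(T_\delta)\le\lim_{J\to\infty}C\delta^{-1}\sum_{j\ge J}2^{-j(\lambda-d+s)}=0.
\]
As $G$ is a countable union of compact sets, $\HH^\lambda(S_u)=0$.
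\smallskip

\textbf{Item ii).} Suppose that $\II(u;x,r_j)\to0$ for some $r_j\searrow0$. Choose $R_j\to\infty$ so slowly that $R_j^{2n-1}\II(u;x,r_j)\to0$. By \eqref{eq:scaling} and \eqref{eq:monotone}, the functions $u_{x,r_j/R_j}$ satisfy the assumptions of Lemma \ref{lem:compact}, and so $x\notin S_u^*$. Therefore $S^*_u\cap K$ is contained in the union of the sets $\bigcap_{j\ge J}T(\delta,2^{-j})$, over all rational $\delta>0$ and all large $J$. For every $j\ge J$, such a set is covered by $C\delta^{-1}2^{j(d-s)}$ balls of radius $2^{1-j}$. So it has finite $\HH^{d-s}$-measure.
\smallskip

\textbf{Item iii).} We claim that there are $R\ge1$ and $\delta>0$, depending only on $\eps$, $f$, and $I$, such that every entropy solution $V$ in $B_R$ with $\II(V;0,R)<\delta$ satisfies $\mathcal D(V;0,1)<\eps$. If not, there are entropy solutions $V_j$ in $B_j$ with $\II(V_j;0,j)<j^{-2n}$ and $\mathcal D(V_j;0,1)\ge\eps$. By \eqref{eq:monotone} and Lemma \ref{lem:compact}, a subsequence converges in $L^1(B_1)$ to an element of $\FF$, which is absurd.

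By scaling, for small $r$ the set in iii) is contained in $T(\delta,Rr)$. By Proposition \ref{prop:interaction}, its measure is at most $C\delta^{-1}(Rr)^{s-d}(Rr)^{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:LPT}, $u$ has regularity $1$ in $\Omega$ if $u_0\in\BV_\loc(\RR^d)$, and it always has regularity $s$ for every $s<1/(2\ell+1)$. Items i) and ii) thus follow from Theorem \ref{thm:local} i). Item iii) is Proposition \ref{prop:lipschitz}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2D}]
Here $d=\ell=2$, so Theorem \ref{thm:main} bounds the dimension of $S_u$ by $1$ and by $9/5$, respectively. By Lemma \ref{lem:composite} iii), every composite shock is simple. Hence Proposition \ref{prop:single} applies at every shock point.
\end{proof}

\appendix
\section{Sharpness of the structure theorem}\label{sec:examples}
The three examples below concern the Burgers flux and have initial data in $L^\infty\cap\BV_\loc$. The first shows that the exponent in Theorem \ref{thm:main} i) cannot be lowered.

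\begin{exa}\label{ex:merge}
Let $u_0$ be equal to $2$ for $y_1<-1$, to $0$ for $|y_1|<1$, and to $-2$ for $y_1>1$. The solution depends only on $(t,y_1)$. Its two shocks have speeds $\pm1$, and they merge into a stationary shock along $H:=\{t=1,\ y_1=0\}$. At each point of $H$ the blow-up $U$ takes the values $-2,0,2$, and $\{U\ge0\}=\{y_1<\max\{-t,0\}\}$. This set is not invariant under translations along $A(0)-A(-2)=(2,-2,\dots)$, so $U\notin\FF$. Hence $S_u^*\supseteq H$, which has dimension $d-1$.
\end{exa}

The other two examples show that no bound below $d$ holds if Definition \ref{def:points} admits only planar shocks, or only simple ones.

For a polynomial $p$ of degree at most $d+1$, let $\nu_p\in\RR^n$ be the vector with $\nu_p\cdot a=p'$. Then $\nu_p\cdot(A(v)-A(k))=p(v)-p(k)$. Suppose that two such polynomials $p,g$ vanish at $\alpha$ and $\beta$, and that $|g|\le p$ on $[\alpha,\beta]$. Then $|\nu_g\cdot h|\le\nu_p\cdot h$ for all $h\in\CC(\alpha,\beta)$. Consequently, for every $1$-Lipschitz function $\phi\colon\RR\to\RR$,
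\begin{equation}\label{eq:corrugated}
E:=\{x:\nu_p\cdot x>\phi(\nu_g\cdot x)\}\quad\text{satisfies}\quad E+\CC(\alpha,\beta)\subseteq E.
\end{equation}
The function $\chi_E$ belongs to $\BV_\loc(\RR^n)$ and is invariant along $A(\beta)-A(\alpha)$, a vector with positive time component. So it is a travelling wave whose profile belongs to $\BV_\loc(\RR^d)$.

For $j\ge1$ let $N_j\subseteq[2j,2j+1]$ be a symmetric self-similar Cantor set of dimension $j/(j+1)$. The set $N:=\bigcup_jN_j$ is closed and has dimension $1$. Let $\psi:=\dist(\cdot,N)$. Looking at the midpoints of the removed intervals, we see that
\begin{equation}\label{eq:porous}
\limsup_{\tau'\to\tau}\frac{\psi(\tau')}{|\tau'-\tau|}>0\qquad\text{for every }\tau\in N.
\end{equation}
Thus, for every $\tau\in N$, some sequence of rescalings $\psi(\tau+r_j\,\cdot)/r_j$ converges locally uniformly to a function $\psi_\tau\ge0$ with $\psi_\tau(0)=0$ and $\psi_\tau\not\equiv0$. Finally, if $p$ and $g$ are linearly independent, the set
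\[
\Sigma:=\{x\in\Omega:\nu_p\cdot x=0,\ \nu_g\cdot x\in N\}
\]
has Hausdorff dimension $(d-1)+1=d$.

\begin{exa}\label{ex:rough}
Let $d\ge2$, $p(v):=1-v^2$, and $g(v):=v(1-v^2)$. Let $E$ be given by \eqref{eq:corrugated} with $\alpha=-1$, $\beta=1$, and $\phi=\psi$. Then $u:=-1+2\chi_E$ is a simple shock, of the kind considered in \cite{Ser}. At every $x\in\Sigma$ it has a blow-up with front $\{\nu_p\cdot z=\psi_\tau(\nu_g\cdot z)\}$, where $\tau=\nu_g\cdot x$. This front is not a hyperplane. So the exceptional set in Theorem \ref{thm:known} has dimension $d$, while $S_u=\emptyset$.
\end{exa}

\begin{exa}\label{ex:three}
Let $d\ge3$, $p(v):=v^2(1-v^2)$, and $g(v):=v^2(1+v)$. Then $0\le g\le p$ on $[-1,0]$, and both polynomials vanish at $-1$ and $0$. Moreover $p\ge0$ on $[0,1]$ and $p(1)=0$. Set
\[
E_1:=\{x:\nu_p\cdot x>-\psi(\nu_g\cdot x)\},\qquad E_2:=\{x:\nu_p\cdot x>0\}.
\]
By \eqref{eq:corrugated}, $u:=-1+\chi_{E_1}+\chi_{E_2}$ is a composite shock with states $-1,0,1$. By \eqref{eq:porous}, at every point of the $d$-dimensional set $\Sigma$ it has a blow-up that attains each of the three states on a nonempty open set.
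\end{exa}

\end{document}
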